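\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Corollary}[Def]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dbar}{\bar{\partial}}
\DeclareMathOperator{\dist}{dist}

\title[An Erd\H{o}s--Tur\'an Theorem in Several Variables]{An Erd\H{o}s--Tur\'an Theorem for \\ Polynomial Interpolation in Several Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The discrepancy of an arbitrary set of nodes for multivariate polynomial interpolation is bounded in terms of its Lebesgue constant. The nodes may lie in any compact subset of $\R^n$, or of a real algebraic manifold, whose extremal function is H\"older continuous. For degree $k$ and Lebesgue constant $\Lambda$, set $\delta=(\log\Lambda+\log^2k)/k$. It is proved that on every set defined by $J$ polynomial inequalities of bounded degree, the proportion of nodes differs from the equilibrium measure by $O(\delta\log^J(1/\delta))$. The Wasserstein distance is $O(\delta\log(1/\delta))$. These bounds are optimal up to logarithmic factors. The proof compares the nodes with the zeros of random polynomial systems by means of the determinant of a Koszul complex. The ball and the sphere are worked out as examples.
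\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Polynomial interpolation is stable only if the nodes are distributed in the right way. On an interval, they must follow the arcsine law. The quantitative study of this phenomenon goes back to Erd\H{o}s and Tur\'an \cite{ET, E}. After work by Blatt \cite{Bl}, the sharp estimate was found by Totik \cite{T}. It bounds the discrepancy of the nodes by a multiple of $\delta\log(1/\delta)$, where $\delta=k^{-1}\log\max(k,C_k)$ and $C_k$ is a constant attached to the node polynomial which plays the role of the Lebesgue constant.

In several variables, one considers a compact set $K\subset\R^n$ and a set $E\subset K$ which is unisolvent for the polynomials of degree at most $k$. Its \emph{Lebesgue constant} and its normalized counting measure are
\[ \Lambda:=\max_{y\in K}\sum_{x\in E}|\ell_x(y)| \qquad\text{and}\qquad \nu:=\frac{1}{\#E}\sum_{x\in E}\delta_x\:, \]
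where the $\ell_x$ are the Lagrange polynomials. The arcsine law is replaced by the \emph{equilibrium measure} $\mu$ of pluripotential theory. It follows from the theorem of Berman, Boucksom and Witt Nystr\"om \cite{BBW} that $\nu\to\mu$ whenever $\Lambda$ grows subexponentially (see \cite{BBCL}).

The problem addressed here is to find the multivariate version of the Erd\H{o}s--Tur\'an--Blatt--Totik estimate. The classical proofs rest on the polynomial whose zeros are the nodes, and this object has no analogue for $n\geq2$. The closest results known to us concern Fekete points. Dinh, Ma and Nguyen \cite{DMN} proved that, under a H\"older regularity assumption, these converge in the Wasserstein distance at the rate $k^{-\beta}$ up to logarithms, with an exponent $\beta\leq1/36$. Their assumption was verified for real submanifolds by Vu \cite{Vu} and for cuspidal sets by Ahn and Nguyen \cite{AN}. Lev and Ortega-Cerd\`a \cite{LO} found the exact rate $k^{-1/2}$ in the different situation that $K$ is a whole complex manifold with a smooth positive metric. For a recent result on Riemann surfaces we refer to Wu \cite{Wu}.

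In this paper we solve the problem up to logarithmic factors. We assume only that the extremal function of $K$ is H\"older continuous, and we allow $K$ to lie in a real algebraic manifold. Let
\begin{equation}\label{deltadef}
\frac{\log\Lambda+\log^2k}{k}\;\leq\;\delta\;\leq\;\frac12\:.
\end{equation}
Our main result (Theorem~\ref{thmdisc}) is the \emph{discrepancy estimate}
\begin{equation}\label{discintro}
\big|\nu(S)-\mu(S)\big|\;\leq\;C\,\delta\,\log^J\frac1\delta\:,
\end{equation}
which holds uniformly for all sets $S$ defined by $J$ polynomial inequalities of degree at most $d$. The constant depends only on $K$, $J$ and $d$. This covers half-spaces, balls, boxes and simplices. The Wasserstein distance of $\nu$ and $\mu$ is at most $C\delta\log(1/\delta)$ (Theorem~\ref{thmholder}). In particular, all nodes with polynomially growing Lebesgue constants converge at the rate $k^{-1}\log^3k$.

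For $J=1$ and $\log\Lambda\geq\log^2k$, the estimate \eqref{discintro} has the same form as Totik's. For polynomially bounded $\Lambda$ it is weaker by one factor $\log k$, and we do not claim that the powers of the logarithms are optimal. Apart from logarithms, neither the dependence on $k$ nor that on $\Lambda$ can be improved, in any dimension (Section~\ref{secball}).

The proof uses the fact that passing from degree $k$ to degree $k+m$ adds a layer of only $O(mk^{n-1})$ dimensions. Let $s$ be a polynomial of degree $m$. We show that exchanging one node set for another changes $\sum_{x\in E}\log|s(x)|$ by a determinant on this layer. Similarly, the $n$-th difference of this sum with respect to the degree agrees, up to a determinant on such layers, with the corresponding sum over the common zeros of $n$ polynomials. The algebra behind the second statement is Cayley's formula for the resultant as the determinant of a Koszul complex \cite{GKZ}; the same pattern of differences appears in the Deligne pairing \cite{Del}. We combine it with H\"ormander's division method \cite{H}, with the formula for the expected zeros of Gaussian sections \cite{SZ}, and with Marchaud's summation over scales \cite{Mar}.

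The paper is organized as follows. Section~\ref{secprelim} fixes the setting and collects the results used from complex analysis. In Section~\ref{secexchange} we compare two node sets, and in Section~\ref{seckoszul} we compare nodes with complete intersections. These comparisons yield an estimate for logarithmic potentials (Section~\ref{secpotential}), from which the discrepancy estimates are derived (Section~\ref{secdisc}). We conclude with the examples of the ball and the sphere (Section~\ref{secex}).

\section{Preliminaries}\label{secprelim}
\subsection{The Equilibrium Measure}
Let $X\subset\PP^M$ be a connected smooth complex projective variety of dimension $n\geq1$, and let $K\subset X\cap\R^M$ be compact. The case $K\subset\R^n$ corresponds to $X=\PP^n$. We denote by $L$ the hyperplane bundle on $X$, by $|\cdot|$ the Fubini--Study metric on its powers, and by $\omega$ the Fubini--Study form. We set
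\[ V_l:=H^0(X,L^l)\:,\qquad N_l:=\dim V_l\:, \]
and normalize $dd^c$ such that $l\omega+dd^c\log|h|$ is the current of integration over the zeros of $h\in V_l$. With $\rho(z):=-\frac12\log(1+|z|^2)$, we define
\begin{equation}\label{udef}
u:=\sup\big\{v \;\big|\; v\text{ is $\omega$-plurisubharmonic on }X\text{ and }v\leq\rho\text{ on }K\big\}\:.
\end{equation}
The function $V_K:=u-\rho$ on $X\cap\C^M$ is the \emph{extremal function} of $K$. It vanishes on $K$, because $\rho$ is itself a competitor in \eqref{udef}.

\begin{Def}
The set $K$ is \textbf{H\"older regular} if $u$ is finite and H\"older continuous on $X$.
\end{Def}

We assume throughout that $K$ is H\"older regular. The equilibrium measure
\[ \mu:=\frac{(\omega+dd^cu)^n}{\deg X} \]
is then a probability measure supported in $K$ (see \cite{GZ, BBW}). The following variant of a well-known argument of B{\l}ocki reduces our assumption to a familiar one.

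\begin{Lemma}\label{lemmaHCP}
Assume that a compact group of unitary transformations of $\PP^M$ acts transitively on $X$, and that $V_K\leq C\dist(\cdot,K)^\alpha$ near $K$ for some $\alpha\in(0,1]$. Then $K$ is H\"older regular.
\end{Lemma}
\begin{proof}
Let $g$ be a group element close to the identity. If $v$ is a competitor in \eqref{udef}, so is $v\circ g-C'\|g-1\|^\alpha$. Hence $u\circ g\leq u+C'\|g-1\|^\alpha$, and transitivity gives the claim.
\end{proof}

For $X=\PP^n$ this is the usual H\"older continuity property of $V_K$. It holds for convex bodies, for closures of bounded Lipschitz domains and for compact subanalytic sets which are the closure of their interior \cite{PP}.

For $h\in V_l$ we write $|h|_u:=|h|\,e^{-lu}$. For a finite tuple $\sigma$ of sections, $|\sigma|$ and $|\sigma|_u$ denote the corresponding Euclidean norms. A polynomial of degree at most $l$ defines an element of $V_l$, and on $K$ the quantity $|h|_u$ is its ordinary modulus. Testing \eqref{udef} with $l^{-1}\log|h|$ gives the Bernstein--Walsh identity
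\[ \|h\|:=\max_K|h|_u=\max_X|h|_u\:. \]

\subsection{Weighted Estimates for Holomorphic Sections}
Let $\|\cdot\|_2$ be the $L^2$-norm defined by $|\cdot|_u$ and $\omega$. We use the following known facts, in which $l_0\geq3$ and the constants depend only on $X$ and $K$.

\begin{itemize}
\item[(a)] For $l\geq l_0$ and $q\geq1$, every $\dbar$-closed $L^l$-valued $(0,q)$-form $b$ of class $L^2$ can be written as $b=\dbar c$ with $\|c\|_2\leq C\|b\|_2$.
\item[(b)] For every $l\geq1$ and $x\in X$ there is a non-zero $h\in V_l$ with $|h|_u(x)\geq c\,\|h\|_2$, where $c>0$.
\item[(c)] For every $d$ there are $\theta\in(0,1]$ and $C$ (depending also on $d$) such that $\int|P|^{-\theta}d\mu\leq C$ for all polynomials $P$ of degree at most $d$ with $\|P\|=1$.
\end{itemize}

Statements (a) and (b) are the H\"ormander--Demailly estimate and the Ohsawa--Takegoshi extension theorem \cite{Dem}. They are applied with the weight $(l-l_0)u$, which differs from $lu$ by a bounded function. For $l<l_0$, statement (b) holds because $L$ has no base points. Statement (c) is a special case of the theorem of Dinh, Nguyen and Sibony \cite{DNS}, by which a Monge--Amp\`ere measure with H\"older continuous potential satisfies $\int e^{-\theta v}d\mu\leq C$ for some $\theta>0$ and all $\omega$-plurisubharmonic $v$ with $\sup v=0$.

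By (a), the higher cohomology of $L^l$ vanishes for $l\geq l_0$. In this range $N_l$ is therefore a polynomial in $l$ with leading term $l^n\deg X/n!$. Increasing $l_0$, we may also assume that $V_l$ consists precisely of the restrictions of the polynomials of degree at most $l$.

From now on we fix $k\geq l_0$. This is no restriction, since \eqref{discintro} is trivial for bounded $k$. All degrees which occur below are at most $2k$. The letter $C$ denotes constants which depend only on $X$, $K$ and on the parameters $A$, $d$, $J$, $\gamma$ in the statements.

Since $u$ is H\"older continuous, the local weight of $L^l$ has oscillation at most $\frac12$ on balls of radius $k^{-C}$. The mean value inequality and Cauchy's estimate on these balls show that for $h\in V_l$,
\begin{gather}
C^{-1}\|h\|_2\leq\|h\|\leq k^C\|h\|_2\:, \label{equiv}\\
|h|_u(y)\leq2\,|h|_u(x)+k^C\,\|h\|\,\dist(x,y)\qquad\text{for all }x,y\in X\:. \label{lip}
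\end{gather}
We fix an orthonormal basis $\sigma_l$ of $V_l$. By (b) and \eqref{equiv},
\begin{equation}\label{bergman}
c\leq|\sigma_l|_u\leq k^C\qquad\text{on }X\:.
\end{equation}

\subsection{Node Sets}
\begin{Def}
A \textbf{node set} of degree $l\geq l_0$ is a set $E\subset K$ of $N_l$ points for which the restriction map $V_l\to\C^E$ is bijective. Its inverse is denoted by $I_E$, and the \textbf{Lebesgue constant} $\Lambda_E$ is the norm of $I_E$ with respect to the maximum norms.
\end{Def}

For every $l\geq l_0$ we fix a \emph{Fekete set} $F_l$, that is, a node set which maximizes the modulus of the Vandermonde determinant. Replacing one of its points by another point of $K$ cannot increase this modulus. Thus the Lagrange polynomials are bounded by one, and
\begin{equation}\label{fekete}
\Lambda_{F_l}\leq N_l\:.
\end{equation}

\section{Exchanging One Node Set for Another}\label{secexchange}
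Let $E$ be a node set of degree $l$, and let $m\geq1$. We introduce the \emph{layer}
\[ W_E:=\big\{w\in V_{l+m}\;\big|\;w=0\text{ on }E\big\}\:,\qquad\dim W_E=N_{l+m}-N_l\:. \]
If $s\in V_m$ has no zero on $E$, then the map
\[ \Phi^E_s:V_l\oplus W_E\to V_{l+m}\:,\qquad(h,w)\mapsto sh+w \]
is an isomorphism. The projection onto $W_E$ along $sV_l$ is given by $\Pi^E_sh=h-s\,I_E(h/s)$, so that
\begin{equation}\label{proj}
\big\|\Pi_s^E\big\|\leq1+\Lambda_E\,\frac{\|s\|}{\min_E|s|}\:.
\end{equation}
The layer does not depend on $s$. Let $s'\in V_m$ be a second section without zeros on $E$. Then $(\Phi^E_{s'})^{-1}\Phi^E_s$ is the identity on $W_E$, and on the quotient $V_l\simeq\C^E$ it acts as multiplication by $s/s'$. Hence
\begin{equation}\label{detPhi}
\det\big((\Phi^E_{s'})^{-1}\Phi^E_s\big)=\prod_{x\in E}\frac{s}{s'}(x)\:.
\end{equation}

\begin{Prp}\label{prpexchange}
Let $E$ and $F$ be node sets of degree $k$. Let $s$ be a polynomial of degree at most $m$, where $1\leq m\leq k$, and assume that $k^{-A}\leq|s|\leq k^A$ on $K$. Then
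\[ \Big|\sum_{x\in E}\log|s(x)|-\sum_{x\in F}\log|s(x)|\Big|\leq C\,m\,k^{n-1}\,\log\big(k\,\Lambda_E\,\Lambda_F\big)\:. \]
\end{Prp}
\begin{proof}
Let $s'\in V_m$ be the section defined by the constant polynomial one. The map $\Psi_s:=(\Phi_s^F)^{-1}\Phi_s^E$ is the identity on $V_k$. On the quotients by $V_k$ it induces $\Pi_s^F:W_E\to W_F$, whose inverse is $\Pi^E_s:W_F\to W_E$. The same holds for $s'$. Computing the determinant of $\Psi_{s'}^{-1}\Psi_s$ in two ways, we obtain from \eqref{detPhi} that
\[ \frac{\prod_{x\in E}s(x)}{\prod_{x\in F}s(x)}=\det\big(\Pi^E_{s'}\,\Pi^F_s\,\big|_{W_E}\big)\:. \]
By \eqref{proj}, every eigenvalue on the right has modulus at most $k^C\Lambda_E\Lambda_F$. The number of eigenvalues is $N_{k+m}-N_k\leq Cmk^{n-1}$. This gives the upper bound, and the lower bound follows by interchanging $E$ and $F$.
\end{proof}

The point of this estimate is that the Lebesgue constants enter once for each dimension of the layer, and not once for each node. It remains to determine the distribution of a single node set.

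\section{Comparison with a Complete Intersection}\label{seckoszul}
In this section we fix integers $j,m,p\geq1$ with
\begin{equation}\label{range}
m\leq j\leq k\qquad\text{and}\qquad j-np\geq l_0\:.
\end{equation}
Given $f=(f_1,\ldots,f_n)\in V_p^n$, we consider the Koszul complexes with terms
\[ \cA_i:={\textstyle\bigwedge^i}\C^n\otimes V_{j-ip}\:,\qquad\cB_i:={\textstyle\bigwedge^i}\C^n\otimes V_{j+m-ip}\qquad(0\leq i\leq n)\:, \]
whose differential $D$ is the contraction with $f$.

\begin{Def}
A pair $(s,f)\in V_m\times V_p^n$ is \textbf{$A$-regular} if all its $n+1$ components have norm at most $k^A$, and if
\[ \max\big(|s|_u,|f_1|_u,\ldots,|f_n|_u\big)\geq k^{-A}\;\text{ on }X\:,\qquad|s|_u\geq k^{-A}\;\text{ on }\bigcup_{i=0}^nF_{j-ip}\:. \]
\end{Def}

\subsection{Division with Polynomial Bounds}
\begin{Lemma}\label{lemmadiv}
Let $(s,f)$ be $A$-regular. Let $b\in\cB_i$, and for $i\geq1$ assume that $Db+sa=0$ with $a\in\cA_{i-1}$ (for $i=0$, set $a=0$). Then
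\[ b=Db'+sa'\qquad\text{with}\qquad b'\in\cB_{i+1}\:,\quad a'\in\cA_i\:,\quad\|b'\|\leq k^C\big(\|b\|+\|a\|\big)\:, \]
where $\cB_{n+1}:=0$.
\end{Lemma}
\begin{proof}
We follow the method of \cite{H}. Set $f_0:=s$. The Koszul complex of $(f_0,\ldots,f_n)$ in degree $j+m$ has the terms $\cB_i\oplus\cA_{i-1}$ and the differential $\hat{D}(b,a)=(Db+sa,-Da)$. The element $\beta:=(b,a)$ is a cycle; note that for $i\geq2$ the relation $s\,Da=0$ implies $Da=0$. It suffices to write $\beta=\hat{D}\beta'$ with $\|\beta'\|\leq k^C\|\beta\|$.

By \eqref{lip}, on every ball of radius $k^{-C}$ one of the functions $|f_r|_u$ is bounded below by $k^{-A}/4$. Thus there is a smooth partition of unity $\chi_0,\ldots,\chi_n$ such that $|f_r|_u\geq k^{-A}/4$ on the support of $\chi_r$, and whose derivatives up to order $n+1$ are bounded by $k^C$. The operator
\[ \Gamma:=\sum_{r=0}^n\chi_r\,f_r^{-1}\,e_r\wedge \]
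satisfies $\hat{D}\Gamma+\Gamma\hat{D}=1$. We let $\hat{D}$ and $\Gamma$ act on the coefficients of forms, so that $\hat{D}$ commutes with $\dbar$. Define $(0,q)$-forms by $\beta_0:=\Gamma\beta$ and $\beta_{q+1}:=\Gamma\dbar\beta_q$. By induction,
\[ \hat{D}\beta_0=\beta\:,\qquad\hat{D}\beta_{q+1}=\dbar\beta_q\:,\qquad\beta_{n+1}=0\:. \]
Since the derivatives act only on the functions $\chi_r$, all these forms are bounded by $k^C\|\beta\|$.

Starting from $c_{n+1}=0$, we now solve
\[ \dbar c_q=\beta_q-\hat{D}c_{q+1}\qquad\text{for }q=n,\ldots,1\:. \]
The right side is $\dbar$-closed in each step. All line bundles involved are powers $L^l$ with $l\geq j-np\geq l_0$, so that (a) gives solutions with $\|c_q\|_2\leq k^C\|\beta\|$. Then $\beta':=\beta_0-\hat{D}c_1$ is holomorphic and $\hat{D}\beta'=\beta$. Its norm is estimated by \eqref{equiv}.
\end{proof}

\subsection{The Determinant of the Koszul Complex}
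For a finite exact complex of finite-dimensional Hilbert spaces with differentials $D_i$, the \emph{torsion} is
\[ \tau:=\prod_i\big({\det}'D_i\big)^{(-1)^i}\:, \]
where $\det'$ is the product of the non-zero singular values. We need its standard properties (see \cite[\S3]{Mil} or \cite[Appendix~A]{GKZ}). The torsion depends only on the volume forms of the terms. Rescaling the volume form of the $i$-th term by $\lambda>0$ multiplies it by $\lambda^{\pm1}$, with a sign which alternates in $i$. Finally, it is multiplicative in short exact sequences of complexes with compatible volume forms.

\begin{Lemma}\label{lemmakoszul}
Assume that $f_1,\ldots,f_n$ intersect transversally in a finite set $Z$, and that $(s,f)$ and $(s',f)$ are both $A$-regular. Then the quantity
\begin{equation}\label{Rdef}
R:=\sum_{i=0}^n(-1)^i\binom{n}{i}\sum_{x\in F_{j-ip}}\log\Big|\frac{s}{s'}(x)\Big|\;-\;\sum_{x\in Z}\log\Big|\frac{s}{s'}(x)\Big|
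\end{equation}
satisfies $|R|\leq C\,m\,j^{n-1}\log k$.
\end{Lemma}
\begin{proof}
We augment the two complexes by the restriction maps to
\[ \cA_{-1}:=H^0(Z,L^j)\qquad\text{and}\qquad\cB_{-1}:=H^0(Z,L^{j+m})\:. \]
The Koszul complex of sheaves resolves $\mathcal{O}_Z$, and by \eqref{range} the line bundles occurring in it have no higher cohomology. Therefore, both augmented complexes are exact. Multiplication by $s$ is an injective chain map $\cA\to\cB$. It is bijective in degree $-1$, because $s$ has no zero on $Z$. The same is true for $s'$. The spaces
\[ \cW_i:={\textstyle\bigwedge^i}\C^n\otimes W_{F_{j-ip}}\quad(0\leq i\leq n)\:,\qquad\cW_{-1}:=0 \]
are complements of both $s\cA_i$ and $s'\cA_i$ in $\cB_i$. Thus the two quotient complexes can be realized on the same spaces $\cW_i$. They are exact, and their differentials are
\[ D_s=\Pi_sD\qquad\text{and}\qquad D_{s'}=\Pi_{s'}D\:, \]
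where $\Pi_s$ and $\Pi_{s'}$ are the projections of Section~\ref{secexchange}, applied componentwise.

We endow $\cW_i$ with the $L^2$-scalar product and fix volume forms on the $\cA_i$. Transport the product volume forms from $\cA_i\oplus\cW_i$ to $\cB_i$ by the isomorphism $\Phi_s$. With these volume forms, the torsion of $\cB$ is $\tau(\cA)\,\tau(\cW,D_s)$. Using $\Phi_{s'}$ instead, we get $\tau(\cA)\,\tau(\cW,D_{s'})$. In degree $i\geq0$, the ratio of the two volume forms is given by the $\binom{n}{i}$-th power of \eqref{detPhi} with $E=F_{j-ip}$. In degree $-1$ it is given by $\prod_Z(s/s')$. Consequently,
\begin{equation}\label{Rtors}
|R|=\big|\log\tau(\cW,D_s)-\log\tau(\cW,D_{s'})\big|\:.
\end{equation}

We next show that all non-zero singular values of $D_s$ lie in $[k^{-C},k^C]$. By \eqref{equiv} we may work with maximum norms. The upper bound follows from \eqref{proj} and \eqref{fekete}. For the lower bound, let $w\in\cW_i$ with $D_sw=0$. If $i\geq1$, this means that $Dw+sa=0$ for some $a\in\cA_{i-1}$. Since $a$ is the interpolant of $-Dw/s$ on a Fekete set, we have $\|a\|\leq k^C\|w\|$. For every $i\geq0$, Lemma~\ref{lemmadiv} now gives $w=Db'+sa'$ with $\|b'\|\leq k^C\|w\|$. Since $D$ maps multiples of $s$ to multiples of $s$,
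\[ w=\Pi_sw=\Pi_sDb'=D_s\big(\Pi_sb'\big)\qquad\text{and}\qquad\|\Pi_sb'\|\leq k^C\|w\|\:. \]
This proves the lower bound. The same argument applies to $s'$. The total dimension of $\cW$ is at most $Cmj^{n-1}$, so the result follows from \eqref{Rtors}.
\end{proof}

\subsection{Averaging over Random Sections}
Let $\sigma$ and $\sigma'$ be tuples in $V_m$, each with at most $k^A$ entries, such that
\begin{equation}\label{balanced}
k^{-A}\leq|\sigma|_u\,,\;|\sigma'|_u\leq k^A\qquad\text{on }X\:.
\end{equation}
For $l_0\leq l\leq k$ we set
\begin{equation}\label{Gdef}
g:=\log\frac{|\sigma|}{|\sigma'|}\qquad\text{and}\qquad G(l):=\sum_{x\in F_l}g(x)-N_l\int g\,d\mu\:.
\end{equation}

\begin{Prp}\label{prpdiff}
Under the assumptions \eqref{range} and \eqref{balanced},
\[ \Big|\sum_{i=0}^n(-1)^i\binom{n}{i}\,G(j-ip)\Big|\leq C\,m\,j^{n-1}\log k\:. \]
\end{Prp}
\begin{proof}
Let $s$, $s'$ and $f_1,\ldots,f_n$ be linear combinations of the entries of $\sigma$, $\sigma'$ and $\sigma_p$, respectively, with independent standard complex Gaussian coefficients. By Bertini's theorem, the $f_r$ almost surely intersect transversally, in $p^n\deg X$ points.

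We claim that for every $B$ there is $A'$ such that, with probability at least $1-k^{-B}$, both $(s,f)$ and $(s',f)$ are $A'$-regular. The upper bounds follow from the tail bound for the coefficients. At a given point, each section is a complex Gaussian whose variance is at least $k^{-C}$, by \eqref{bergman} and \eqref{balanced}. Thus its modulus $|\cdot|_u$ is smaller than $t$ with probability at most $k^Ct^2$. A union bound gives the lower bounds on the Fekete sets. For the remaining condition, choose an $\eta$-net of $X$ with $O(\eta^{-2n})$ points. Suppose that the upper bounds hold and that $s,f_1,\ldots,f_n$ are all smaller than $\eta$ at some point. Then by \eqref{lip} they are all smaller than $k^C\eta$ at a point of the net. By independence, this has probability at most
\[ C\,\eta^{-2n}\,\big(k^C\eta^2\big)^{n+1}\leq k^{C}\eta^2\:. \]
Taking for $\eta$ a sufficiently large negative power of $k$ proves the claim.

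The random variable $R$ in \eqref{Rdef} is a sum of $O(k^n)$ terms $\pm\log|s/s'|(x)$. Conditionally on $f$, each of them has mean $\pm g(x)$ and second moment $O(\log^2k)$. Hence $\Ex R^2\leq Ck^{2n+2}$. We choose $B=2n+2$. Applying Lemma~\ref{lemmakoszul} on the regular event and the Cauchy--Schwarz inequality on its complement, we obtain
\begin{equation}\label{ER}
|\Ex R|\leq C\,m\,j^{n-1}\log k\:.
\end{equation}

The expected counting measure of $Z$ is $T^n$, where $T:=p\omega+dd^c\log|\sigma_p|$ (see \cite{SZ}). Therefore,
\[ \Ex R=\sum_{i=0}^n(-1)^i\binom{n}{i}\sum_{x\in F_{j-ip}}g(x)-\int g\,T^n\:. \]
Set $T':=p(\omega+dd^cu)$, so that $T-T'=dd^c\log|\sigma_p|_u$. Integration by parts gives
\[ \int g\,\big(T^n-T'^n\big)=\sum_{r=0}^{n-1}\int\log|\sigma_p|_u\;dd^cg\wedge T^r\wedge T'^{\,n-1-r}\:. \]
The form $dd^cg$ is the difference of two semipositive forms cohomologous to $m\omega$. In view of \eqref{bergman}, the right side is thus bounded by $Cmp^{n-1}\log k$. Finally, since $N_l$ is a polynomial with leading term $l^n\deg X/n!$,
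\[ T'^n=p^n\deg X\;\mu=\sum_{i=0}^n(-1)^i\binom{n}{i}\,N_{j-ip}\;\mu\:. \]
Inserting these relations into \eqref{ER} completes the proof.
\end{proof}

\section{An Estimate for Logarithmic Potentials}\label{secpotential}
Proposition~\ref{prpdiff} says that on every scale, $G$ is close to a polynomial of degree less than $n$. We now add up the errors of the different scales.

\begin{Prp}\label{prpscales}
Let $1\leq m\leq k$ and assume \eqref{balanced}. Then
\[ |G(k)|\leq C\,m\,k^{n-1}\log^2k\:. \]
\end{Prp}
\begin{proof}
Since $|g|\leq2A\log k$, we have the trivial bound
\begin{equation}\label{trivial}
|G(l)|\leq C\,l^n\log k\:.
\end{equation}
Set $a_i:=2^i\max(m,l_0)$. If $k<(n+1)a_0$, the claim follows from \eqref{trivial}. Otherwise, let $r$ be the largest index with $(n+1)a_r\leq k$. For $0\leq i\leq r$ we consider the arithmetic progression
\[ \Sigma_i:=\big\{l\equiv k\!\!\pmod{a_i}\;\big|\;a_i\leq l\leq\min\big(k,\,2(n+1)a_i\big)\big\}\:. \]
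It has at most $2n+2$ elements, and exactly $n$ of them are smaller than $(n+1)a_i$. Let $Q_i$ be the polynomial of degree less than $n$ which agrees with $G$ at these $n$ points. Applying Proposition~\ref{prpdiff} with $p=a_i$ successively to the other elements $j\in\Sigma_i$, we find that
\begin{equation}\label{GQ}
|G-Q_i|\leq C\,m\,a_i^{n-1}\log k\qquad\text{on }\Sigma_i\:.
\end{equation}

If a polynomial of degree less than $n$ is bounded by one at $n$ points of $[0,k]$ with spacing $a$, then by Lagrange's formula its value at $k$ is at most $C(k/a)^{n-1}$. For $i<r$, the interpolation points of $Q_{i+1}$ belong to $\Sigma_i$. Hence \eqref{GQ} implies that
\[ |Q_{i+1}(k)-Q_i(k)|\leq C\,m\,k^{n-1}\log k\:. \]
The same bound holds for $|Q_0(k)|$ by \eqref{trivial}. It also holds for $|G(k)-Q_r(k)|$, because $k\in\Sigma_r$. Since $r\leq C\log k$, summation gives the claim.
\end{proof}

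For the rest of the paper, $E$ is an arbitrary node set of degree $k$, with Lebesgue constant $\Lambda$ and normalized counting measure $\nu$, and $\delta$ is any number satisfying \eqref{deltadef}.

\begin{Thm}\label{thmpotential}
Let $m\geq1$, and let $s$ be a complex polynomial of degree at most $m$ with $k^{-A}\leq|s|\leq k^A$ on $K$. Then
\[ \Big|\int\log|s|\;d(\nu-\mu)\Big|\leq C\,m\,\delta\:. \]
\end{Thm}
\begin{proof}
For $m>k$ the claim is trivial, because then $m\delta\geq\log^2k$. Let $m\leq k$. By \eqref{bergman} we can choose $\varepsilon=k^{-C}$ such that $\varepsilon|\sigma_m|_u\leq k^{-A-1}$. The tuples
\[ \sigma:=(s,\varepsilon\sigma_m)\qquad\text{and}\qquad\sigma':=(1,\varepsilon\sigma_m) \]
in $V_m$ satisfy \eqref{balanced} with a larger value of $A$. On $K$, the function $g$ in \eqref{Gdef} differs from $\log|s|$ by at most $k^{-2}$. Since $N_k\geq k^n/C$, Proposition~\ref{prpscales} proves the theorem for $E=F_k$. The general case follows from Proposition~\ref{prpexchange} and \eqref{fekete}.
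\end{proof}

\section{The Discrepancy Estimates}\label{secdisc}
So far, we have not used that $K$ is real. This assumption enters only now, when we approximate test functions by polynomials and rational functions.

\subsection{Rational and H\"older Continuous Test Functions}
\begin{Lemma}\label{lemmarational}
Let $q$ and $w$ be polynomials of degree at most $m\geq1$ such that $k^{-A}\leq|w|\leq k^A$ and $|q|\leq|w|$ on $K$. Then
\[ \Big|\int\frac{q}{w}\;d(\nu-\mu)\Big|\leq C\,m\,\delta\:. \]
\end{Lemma}
\begin{proof}
Expanding the logarithm, one sees that on $K$,
\[ \frac{q}{w}=\frac{2}{\pi}\int_0^{2\pi}e^{-i\varphi}\,\log\Big|w+\frac{e^{i\varphi}}{2}\,q\Big|\;d\varphi\:. \]
Theorem~\ref{thmpotential} applies to each of the polynomials on the right, with $A+1$ in place of $A$.
\end{proof}

\begin{Thm}\label{thmholder}
Let $\phi$ be a function with $\|\phi\|_{C^\gamma}\leq1$ on a fixed cube containing $K$, where for $\gamma=1$ we mean the Lipschitz norm. Then
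\[ \Big|\int\phi\;d(\nu-\mu)\Big|\leq\begin{cases}C\,\delta^\gamma&\text{if }0<\gamma<1\\ C\,\delta\log(1/\delta)&\text{if }\gamma=1\\ C\,\delta&\text{if }\gamma>1\:.\end{cases} \]
In particular, the Wasserstein distance satisfies $W_1(\nu,\mu)\leq C\delta\log(1/\delta)$.
\end{Thm}
\begin{proof}
By Jackson's theorem there are polynomials $q_i$ of degree at most $2^i$ with $|\phi-q_i|\leq C2^{-\gamma i}$ on the cube. Choose $I$ with $2^I\leq1/\delta<2^{I+1}$. Applying Lemma~\ref{lemmarational} with $w=1$ to suitable multiples of $q_0$ and of $q_{i+1}-q_i$, we get
\[ \Big|\int\phi\;d(\nu-\mu)\Big|\leq C\,\delta\sum_{i=0}^I2^{(1-\gamma)i}+C\,2^{-\gamma I}\:, \]
which gives the three bounds. The last statement follows by Kantorovich duality, since Lipschitz functions extend from $K$ to the cube.
\end{proof}

\subsection{Sets Defined by Polynomial Inequalities}
Approximating a characteristic function by polynomials would lead to the error $\sqrt{\delta}$ at best. Rational functions avoid this loss, because the size of the denominator enters Lemma~\ref{lemmarational} only through the exponent $A$.

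\begin{Thm}\label{thmdisc}
\textbf{(Erd\H{o}s--Tur\'an theorem in several variables)}
Let $K$ be H\"older regular, let $E\subset K$ be a node set of degree $k$ with Lebesgue constant $\Lambda$, and let $\delta$ satisfy \eqref{deltadef}. Let $P_1,\ldots,P_J$ be real polynomials of degree at most $d$, and set
\[ S:=\big\{x\in K\;\big|\;P_1(x)>0,\ldots,P_J(x)>0\big\}\:, \]
where any of the inequalities may be replaced by the non-strict one. Then
\[ \big|\nu(S)-\mu(S)\big|\leq C\,\delta\,\log^J\frac1\delta\:, \]
with a constant which depends only on $X$, $K$, $d$ and $J$.
\end{Thm}
\begin{proof}
Discarding polynomials which vanish identically on $K$, we may assume that $\|P_i\|=1$. With $\theta$ as in (c), we set $\lambda:=\delta^{1/\theta}$ and $\eta:=\lambda^2$. Note that $\eta\geq k^{-2/\theta}$. For $|t|\leq1$ we define
\[ H(t):=\frac12+\frac1\pi\int_\eta^{1/\eta}\frac{\xi t}{t^2+\xi^2}\,\frac{d\xi}{\xi}\:. \]
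For $t\neq0$ the integral equals $\arctan(1/(\eta t))-\arctan(\eta/t)$. Thus $0\leq H\leq1$, and $H$ differs from the characteristic function of $(0,\infty)$, or of $[0,\infty)$, by at most
\[ \eta+\min\Big(1,\frac{\eta}{|t|}\Big)\;\leq\;2\lambda+\frac{2\lambda^2}{t^2+\lambda^2}\:. \]
Setting $\phi:=\prod_iH(P_i)$, it follows that on $K$,
\begin{equation}\label{approx}
|\phi-\chi_S|\leq2J\lambda+2\sum_{i=1}^J\frac{\lambda^2}{P_i^2+\lambda^2}\:.
\end{equation}
By (c),
\[ \int\frac{\lambda^2}{P_i^2+\lambda^2}\,d\mu\leq\lambda^\theta\int|P_i|^{-\theta}d\mu\leq C\delta\:. \]
By Lemma~\ref{lemmarational}, the same bound holds with $\nu$ in place of $\mu$. Hence the right side of \eqref{approx} has integral at most $C\delta$ with respect to both measures.

It remains to estimate $\int\phi\,d(\nu-\mu)$. Multiplying out, we write $\phi$ as a superposition of the rational functions
\[ \prod_{i\in\mathcal{I}}\frac{\xi_iP_i}{P_i^2+\xi_i^2}\qquad\text{with}\qquad\mathcal{I}\subset\{1,\ldots,J\}\:,\quad\eta\leq\xi_i\leq1/\eta\:, \]
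against a measure of total mass at most $C\log^J(1/\delta)$. These functions have degree at most $2dJ$. On $K$ they are bounded by one, and their denominators lie between $k^{-C}$ and $k^C$. Lemma~\ref{lemmarational} bounds the contribution of each of them by $C\delta$.
\end{proof}

One half of this estimate survives if there are more nodes than degrees of freedom.

\begin{Corollary}
Let $Y\subset K$ be a finite set such that $\|h\|\leq\Lambda'\max_Y|h|$ for all $h\in V_k$. Assume that \eqref{deltadef} holds with $\Lambda:=N_k\Lambda'$. Then for every set $S$ as in Theorem~\ref{thmdisc},
\[ \#(Y\cap S)\geq N_k\Big(\mu(S)-C\,\delta\log^J\frac1\delta\Big)\:. \]
\end{Corollary}
\begin{proof}
Choose $N_k$ points of $Y$ which maximize the modulus of the Vandermonde determinant. Their Lagrange polynomials are bounded by one on $Y$, and thus by $\Lambda'$ on $K$. Now apply Theorem~\ref{thmdisc} to these points.
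\end{proof}

\section{Examples}\label{secex}
\subsection{The Ball and the Optimality of the Estimates}\label{secball}
Let $K$ be the closed unit ball of $\R^n$. Its equilibrium measure is $d\mu=c_n(1-|x|^2)^{-1/2}dx$ (see \cite{BT}). For $1/k\leq t\leq1$ we consider the contracted Fekete set
\[ E:=(\cosh t)^{-1}\,F_k\:. \]
By Chebyshev's inequality on the lines through the origin, a real polynomial of degree $k$ which is bounded by one on $K$ is bounded by $e^{kt}$ on the ball of radius $\cosh t$. Hence $\Lambda_E\leq N_k\,e^{kt}$. The shell $S:=\{x\in K\mid|x|^2>(\cosh t)^{-2}\}$ contains no node, so that
\[ \big|\nu(S)-\mu(S)\big|=\mu(S)\geq c\,t\:. \]

If $t$ is small and $t\geq k^{-1}\log^2k$, then \eqref{deltadef} holds with $\delta=Ct$. In this range, Theorem~\ref{thmdisc} with $J=1$ is therefore sharp up to the factor $\log(1/\delta)$. The choice $t=1/k$ gives nodes with a polynomially bounded Lebesgue constant and with discrepancy at least $c/k$.

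The exponent in the Wasserstein estimate cannot be improved for any choice of nodes. Namely, $\mu$ has a bounded density on the ball of radius $\frac12$, and $E$ has only $O(k^n)$ points. Testing with the function $\dist(\cdot,E)$ thus gives $W_1(\nu,\mu)\geq c/k$.

\subsection{The Sphere}
Let $K=S^n\subset\R^{n+1}$, and let $X$ be the quadric $z_1^2+\cdots+z_{n+1}^2=z_0^2$. Then $V_k$ is the space of spherical harmonics of degree at most $k$. Every affine point of $X$ can be written as $z=x\cosh r+iy\sinh r$ with $r\geq0$ and orthonormal vectors $x,y\in\R^{n+1}$. For a competitor $v$ in \eqref{udef}, the function
\[ \zeta\mapsto(v-\rho)(x\cos\zeta+y\sin\zeta) \]
is subharmonic, non-positive for real $\zeta$, and bounded above by $|\operatorname{Im}\zeta|+O(1)$. It is therefore at most $|\operatorname{Im}\zeta|$, which shows that $V_K(z)\leq r\leq\dist(z,K)$. After replacing $z_0$ by $iz_0$, the group $\mathrm{SO}(n+2)$ acts transitively on $X$. By Lemma~\ref{lemmaHCP}, the sphere is H\"older regular. Being rotation invariant, $\mu$ is the normalized surface measure.

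Since a spherical cap is defined by one linear inequality, Theorems~\ref{thmholder} and~\ref{thmdisc} give the following quantitative version of the equidistribution theorem of Marzo and Ortega-Cerd\`a \cite{MO}.

\begin{Corollary}
Let $k\geq2$, and let $E\subset S^n$ be unisolvent for the spherical harmonics of degree at most $k$, with Lebesgue constant at most $k^A$. Then the spherical cap discrepancy of $E$ and the Wasserstein distance of $\nu$ from the uniform measure are both at most $C\,k^{-1}\log^3k$, where $C$ depends only on $n$ and $A$. This applies in particular to the Fekete points.
\end{Corollary}

\end{document}
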